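# Lower Bounds Modulo Nondeterminism: A Superlinear Bound for Nondeterministic Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathsf{E}^{\mathsf{NP}}$ contains a language that requires nondeterministic circuits of size $\Omega(n\sqrt{\log n})$ at all sufficiently large input lengths. There is no restriction on depth, fan-out, or the number of guessed bits. To our knowledge, no superlinear bound against nondeterministic circuits was known for this class. The bound persists, with wires counted, when gates may compute arbitrary functions of $n^{0.99}$ arguments. The recent refutation of the Exponential Time Hypothesis yields lower bounds against deterministic circuits by Williams's method, but for nondeterministic circuits that method encounters a quantifier alternation. We remove the alternation with a greedy procedure that either writes a given function as an exact integer combination of witness counts, or finds a set that is hard for nondeterministic circuits.

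## 1 Introduction

**Background.** A *nondeterministic circuit* $C(x,y)$ accepts an input $x$ if $C(x,y)=1$ for some $y$. It is the nonuniform counterpart of a proof system [3]: the string $y$ is a proof, and $C$ checks it. Up to constant factors, nondeterministic circuit size is also the size of a smallest CNF encoding with auxiliary variables, the form in which constraints are given to SAT solvers (see for example [4]).

Proving superlinear circuit lower bounds is an old problem. Gate elimination has reached $3.1n-o(n)$ for deterministic circuits [12]. For nondeterministic circuits, Morizumi [14] proved a bound of $3(n-1)$ for parity, over the binary basis without XOR and its negation. Diagonalization gives hard languages in the polynomial hierarchy [10], but these are not known to be decidable in time $2^{O(n)}$, even with a SAT oracle. The class $\mathsf{E}^{\mathsf{NP}}$ of languages so decidable has therefore been a standard target. Relative to some oracle it has linear-size circuits [19].

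For deterministic circuits this target has just been reached. It was known that $\mathsf{E}^{\mathsf{NP}}$ has no linear-size circuits if the Exponential Time Hypothesis fails [17, 9], and the hypothesis was refuted in October 2026 [15, 2]. The argument is to guess a small circuit describing an exponentially long computation, and then to verify the description with a fast satisfiability algorithm.

Nondeterministic circuits present an obstacle to this argument. Such a circuit reveals a bit of the computation only when given a suitable witness. A satisfiability algorithm can check that the revealed bits never conflict, but a circuit that reveals nothing passes this check. One must also verify that *for every* position *there exists* a witness. The new algorithms decide satisfiability and count solutions, and they are not known to decide statements with this alternation in subexponential time. This leaves the question of whether $\mathsf{E}^{\mathsf{NP}}$ has nondeterministic circuits of linear size.

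**Contributions.** We answer the question in the negative. We give a language in $\mathsf{E}^{\mathsf{NP}}$ whose nondeterministic circuits, and whose CNF encodings, have size $\Omega(n\sqrt{\log n})$ for all large $n$ (Corollary 6.2).

Our main theorem is stronger in two respects (Theorem 6.1). First, it applies to existentially quantified conjunctions of *arbitrary* constraints of arity at most $b$, where $b$ may be as large as a small constant fraction of $n$. The lower bound on total length is then $\Omega(n\sqrt{\log(n/b)})$. In particular, the circuit that checks proofs may have gates for any oracle on short queries. Second, no formula below the bound can define a subset of the hard set that contains even a $2^{-b}$ fraction of it.

The proof passes through *expansions*, which are integer linear combinations of functions that count witnesses. It has three parts.

- We show how to *thin* the witnesses of a formula by hashing (Section 3). Afterwards, some inputs have exactly one witness, while others may still have exponentially many. We prove that the former outweigh the latter, provided that having $X$ witnesses is charged at only $X^q-1$, for a suitably small $q>0$.

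- We build an expansion of a given function $f$ by repeatedly subtracting a multiple of a witness count from a residual $R$ (Section 4). Each round asks for a formula defining part of a set on which $R$ is nearly constant. If there is one, thinning it decreases $\sum_x|R(x)|^q$. If there is none, the set is the hard set that we seek.

- We construct a function that has no short expansion (Section 5). An expansion has a value at every input, so it can be verified by counting alone. On this function, the procedure must therefore stop at a hard set.

The first two parts are the new ones. They build on the isolation technique of Valiant and Vazirani [16] and on the hash functions of Ishai, Kushilevitz, Ostrovsky and Sahai [8]. Greedy decomposition is familiar from matching pursuit [13] and hard-core set constructions [7], and Korten [11] also uses an NP oracle to compress an object until a hard piece appears. What we add is the concave potential, together with a choice of hash length suited to it. These give an exact identity although isolation may fail on most inputs in every round.

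The third part adapts known methods: Williams's treatment of linear combinations [18], the diagonalization of Fortnow and Santhanam [5], and its constructive use by Chen, Lyu and Williams [1]. Apart from textbook facts, the only result that we use without proof is the counting algorithm of [15, 2], in the form given by Gaspers [6] (Theorem 2.2). Two routine proofs appear in the appendix.

## 2 Preliminaries

Logarithms are binary. We write $[P]$ for $1$ if the statement $P$ holds, and for $0$ otherwise. An *oracle algorithm* is a deterministic algorithm with a SAT oracle. Suppose that a property of strings of length $2^{O(n)}$ can be tested in time $2^{O(n)}$. Then, by prefix search, an oracle algorithm can find a string with the property, or report that none exists, in time $2^{O(n)}$.

**Systems.** A *constraint* consists of a nonempty tuple of distinct Boolean variables and an arbitrary Boolean function of them, given by its truth table. Its *arity* is the length of the tuple. A *system* $\varphi$ is a conjunction of constraints, together with a list $x_1,\dots,x_n$ of *input variables*. The other variables that occur in $\varphi$ are *auxiliary*. The *length* of $\varphi$ is the sum of the arities of its constraints. An *$(s,b)$-system* is a system of length at most $s$ in which all arities are at most $b$. It can be encoded with $2^b\,\mathrm{poly}(n+s)$ bits.

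A *witness* for $x\in\{0,1\}^n$ is an assignment to the auxiliary variables that, together with $x$, satisfies $\varphi$. We write $\#\varphi(x)$ for the number of witnesses for $x$. The set *defined* by $\varphi$ is
$$D(\varphi)=\{x\in\{0,1\}^n \mid \#\varphi(x)>0\}.$$

**Circuits.** Unless stated otherwise, gates compute arbitrary functions of at most two arguments. Introducing a variable and a constraint for each gate, and a unary constraint for the output, gives the following.

**Proposition 2.1** *Suppose that $A$ is accepted by a nondeterministic circuit with $g$ gates and $W$ wires, where each gate computes an arbitrary function of fewer than $b$ arguments. Then $A$ is defined by a $(W+g+1,b)$-system.*

**Counting.** We rely on the following result.

**Theorem 2.2** ([6, Theorem 27], following [15, 2]) *There are a constant $c_0$ and a deterministic algorithm that, given integers $L\ge b\ge2$ and an $(L,b)$-system without input variables, counts its satisfying assignments in time*
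$$2^{c_0L/\sqrt{\log(2+L/b)}}.$$

The theorem is stated in [6] for constraints with values in a commutative ring, whose arities are at most $b$ and sum to $L$. To obtain the form above, pad the system with unary constraints that force a new variable to $0$, and use the ring $\mathbb Z/2^{L+1}\mathbb Z$. Reading the tables, performing ring operations, and changing the machine model affect only $c_0$.

**Parameters.** Let $\varepsilon\in(0,1/16]$ be a rational constant, to be fixed in Section 5.

**Definition 2.3** A triple $(n,b,s)$ of positive integers is *admissible* if
$$n^{3/4}\le b\le\varepsilon n\qquad\text{and}\qquad n\le s\le\varepsilon n\sqrt{\log(n/b)}.$$

Throughout, $(n,b,s)$ is admissible and $n$ is sufficiently large. Our algorithms receive the triple as part of their input and make no reference to $\varepsilon$. *The constants hidden by $O(\cdot)$ never depend on $\varepsilon$.* Note that $\mathrm{poly}(n,2^b)=2^{O(\varepsilon n)}$.

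**Proposition 2.4** *Fix an integer $C\ge1$. The satisfying assignments of a $(Cs,b)$-system without input variables can be counted in time $2^{O(\varepsilon n)}$. The same time suffices to compute $\#\varphi(x)$, given a $(Cs,b)$-system $\varphi$ with $n$ inputs and $x\in\{0,1\}^n$.*

**Proof.** With $L=Cs$, the exponent in Theorem 2.2 is at most $c_0Cs/\sqrt{\log(n/b)}\le c_0C\varepsilon n$. For the second claim, fix the inputs with $n\le s$ unary constraints, and regard all variables as auxiliary. $\Box$

## 3 Thinning witnesses

In this section we add hashing constraints to a system while increasing its length by only a constant factor. We use a version of the construction in [8], which is proved in Appendix A.

**Lemma 3.1** *For each $s\ge2$ there is a distribution on functions $h:\{0,1\}^s\to\{0,1\}^{s+1}$ with the following properties.*

- *For all $y\ne y'$, the pair $(h(y),h(y'))$ is uniformly distributed.*
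- *For each $h$ in the support, there is a system $\theta_h$ of length $O(s)$, with arities $O(\sqrt{s\log s})$ and inputs $(y,z)$, such that $\#\theta_h(y,z)=[z=h(y)]$.*

For the rest of the article, set
$$t=\lceil s^{1/3}\rceil,\qquad w=300t^2,\qquad q=1/w.$$
Since $s\le n\sqrt{\log n}$ and $b\ge n^{3/4}$, both $w$ and $\sqrt{s\log s}$ are $o(b)$.

**Definition 3.2** The *gain* of an integer $X\ge0$ is
$$\mathrm{gain}(X)=\begin{cases}0&\text{if }X=0,\\ 1/2&\text{if }X=1,\\ 1-X^q&\text{if }X\ge2.\end{cases}$$

To see where this definition comes from, suppose that we try to cancel a number close to $a$ by subtracting $aX$. Nothing happens if $X=0$, and we succeed if $X=1$. If $X\ge2$, the absolute value may grow by a factor of $X$, but its $q$th power grows by a factor of at most $X^q$.

**Lemma 3.3** *There is an absolute integer constant $c_1$ such that, for each $(s,b)$-system $\varphi$ with $n$ inputs, there is a $(c_1s,b)$-system $\psi$ with $D(\psi)\subseteq D(\varphi)$ and*
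$$\sum_{x\in\{0,1\}^n}\mathrm{gain}(\#\psi(x))\ \ge\ 2^{-w}\,|D(\varphi)|.$$

Different inputs call for different hash lengths. We will average over all lengths, with weights that increase slowly. Under these weights, every input in $D(\varphi)$ has positive expected gain.

**Proof.** By adding variables that are forced to $0$, we may assume that $\varphi$ has exactly $s$ auxiliary variables $y$ and has length at most $2s$. Draw $h$ as in Lemma 3.1. For $0\le i\le s+1$, let $\psi_{h,i}$ be the system
$$\varphi(x,y)\ \wedge\ \theta_h(y,z)\ \wedge\ (z_1=0)\wedge\dots\wedge(z_i=0)$$
with inputs $x$. It is a $(c_1s,b)$-system for a suitable $c_1$, and $D(\psi_{h,i})\subseteq D(\varphi)$.

Fix $x\in D(\varphi)$ and put $g=\#\varphi(x)$, so that $1\le g\le2^s$. The random variable $X_i=\#\psi_{h,i}(x)$ counts the witnesses for $x$ whose hash begins with $i$ zeros. Its mean is $\mu_i=g2^{-i}$. Let $k=\lceil\log g\rceil+1$. Then $1\le k\le s+1$ and $1/4<\mu_k\le1/2$. Every integer $X\ge0$ satisfies $[X=1]\ge X-X(X-1)$, so pairwise independence gives
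$$\Pr[X_k=1]\ \ge\ \mu_k-\mu_k^2\ \ge\ 3/16.$$

Every integer $X\ge0$ also satisfies $\mathrm{gain}(X)\ge\frac12[X=1]-((1+X)^q-1)$. By Jensen's inequality,
$$\mathbb E\,\mathrm{gain}(X_i)\ \ge\ \tfrac12\Pr[X_i=1]-\big((1+\mu_i)^q-1\big).$$
Write $d=k-i$, so that $\mu_i\le2^{d-1}$. Keeping the positive term only for $i=k$, we obtain
$$\sum_{i=0}^{s+1}2^{(i-k)/t}\,\mathbb E\,\mathrm{gain}(X_i)\ \ge\ \frac3{32}-\sum_{d\in\mathbb Z}2^{-d/t}\big((1+2^{d-1})^q-1\big).\tag{1}$$

We bound the last sum in two parts. For $d\le0$, use $(1+\mu)^q-1\le q\mu$ and $t\ge2$. These terms contribute at most
$$q\sum_{d\le0}2^{d/2-1}\ \le\ 2q.$$
For $d\ge1$, we have $(1+2^{d-1})^q-1\le2^{qd}-1\le qd\,2^{qd}$. Put $\rho=2^{-1/(2t)}$. Since $q\le1/(2t)$ and $1-\rho\ge1/(4t)$, these terms contribute at most
$$q\sum_{d\ge1}d\rho^d\ \le\ \frac{q}{(1-\rho)^2}\ \le\ 16qt^2.$$
The two parts total at most $17qt^2=17/300<1/16$. Hence the right side of (1) is at least $1/32$.

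Now multiply (1) by $2^{k/t}\ge1$ and sum over $x\in D(\varphi)$. Inputs outside $D(\varphi)$ have gain $0$, so
$$\sum_{i=0}^{s+1}2^{i/t}\ \mathbb E\sum_{x}\mathrm{gain}(\#\psi_{h,i}(x))\ \ge\ \frac{|D(\varphi)|}{32}.$$
As $s\le t^3$, the weights $2^{i/t}$ sum to at most $(t^3+2)2^{t^2+1}\le2^{2t^2+1}$. Thus some choice of $h$ and $i$ has total gain at least $2^{-2t^2-6}|D(\varphi)|\ge2^{-w}|D(\varphi)|$. $\Box$

## 4 From definitions to expansions

### 4.1 Expansions and immune sets

We first name the two possible outputs of our procedure.

**Definition 4.1** An *expansion* of a function $f:\{0,1\}^n\to\mathbb Z$ is a list of pairs $(a_j,\psi_j)$, where each $a_j$ is an integer and each $\psi_j$ is a $(c_1s,b)$-system with $n$ inputs, such that
$$f(x)=\sum_j a_j\cdot\#\psi_j(x)\qquad\text{for all }x\in\{0,1\}^n.$$
The expansion is *short* if its encoding has at most $2^{3b}$ bits. We take encodings to be self-delimiting, so that they can be padded.

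**Definition 4.2** A set $A\subseteq\{0,1\}^n$ is *immune* if it is nonempty and each $(s,b)$-system $\varphi$ with $D(\varphi)\subseteq A$ has $|D(\varphi)|<2^{-b}|A|$.

In each round, the procedure searches for a system of the following kind. The rounding is there so that the condition can be tested with integer arithmetic.

**Definition 4.3** A $(c_1s,b)$-system $\psi$ with $n$ inputs is *useful* for a set $A$ if $D(\psi)\subseteq A$ and
$$\sum_{x\in A}\big\lfloor2^{w+b+1}\,\mathrm{gain}(\#\psi(x))\big\rfloor\ \ge\ |A|.$$

**Lemma 4.4** *Each nonempty set $A\subseteq\{0,1\}^n$ that is not immune has a useful system. Given $A$ and $\psi$, usefulness can be tested in time $2^{O(n)}$.*

**Proof.** Take an $(s,b)$-system $\varphi$ with $D(\varphi)\subseteq A$ and $|D(\varphi)|\ge2^{-b}|A|$, and let $\psi$ be given by Lemma 3.3. Before rounding, the sum in Definition 4.3 is at least $2|A|$. Rounding loses at most $|A|$.

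To test usefulness, compute all values $\#\psi(x)$ by Proposition 2.4. For $K=2^{w+b+1}$ and $X\ge2$, we have $\lfloor K\cdot\mathrm{gain}(X)\rfloor=K-\lceil(K^wX)^{1/w}\rceil$. This is computed by binary search on integers with $\mathrm{poly}(n)$ bits. $\Box$

### 4.2 A greedy procedure

The *head* of a nonzero integer $v$ is obtained by keeping its sign and the first $w+1$ binary digits of $|v|$, and replacing any further digits with zeros. If $a$ is the head of $v$, then $a$ and $v$ have the same sign and
$$|a|\le|v|\le(1+2^{-w})|a|.\tag{2}$$

Let $R:\{0,1\}^n\to\mathbb Z$. Its *potential* is
$$P(R)=\sum_x|R(x)|^q.$$
For a head $a$, let $A_a$ be the set of $x$ such that $R(x)$ is nonzero and has head $a$. When $R$ is not identically zero, we call $a$ *dominant* if it maximizes $|A_a|\,|a|^q$. Equivalently, it maximizes the integer $|A_a|^w|a|$. Set
$$H=2^{w+1}(nw+1),\qquad\delta=2^{-w-b-2}/H.$$

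**Lemma 4.5** *Suppose that $0<P(R)\le2^n$, that $a$ is dominant, and that $\psi$ is useful for $A_a$. Then $|a|\le2^{nw}$, and the function $R'=R-a\cdot\#\psi$ satisfies $P(R')\le(1-\delta)P(R)$.*

**Proof.** The bound on $P(R)$ implies that $|R(x)|\le2^{nw}$ for all $x$, and so $|a|\le2^{nw}$. A head is determined by its sign, its number of digits, and at most $w$ digits after the leading one. Hence at most $H$ heads occur. By (2) and dominance,
$$P(R)\le2H\,|A_a|\,|a|^q.\tag{3}$$

Since $D(\psi)\subseteq A_a$, the functions $R$ and $R'$ agree outside $A_a$. Let $x\in A_a$ and $X=\#\psi(x)$. We claim that
$$|R'(x)|^q\ \le\ |R(x)|^q-|a|^q\,\mathrm{gain}(X).\tag{4}$$
There are three cases.

- If $X=0$, the two sides are equal.
- If $X=1$, then (2) gives $|R'(x)|\le2^{-w}|a|$. Thus $|R'(x)|^q\le|a|^q/2\le|R(x)|^q-|a|^q/2$.
- If $X\ge2$, then (2) gives $|R(x)|\le X|a|$. As $R(x)$ and $a$ have the same sign, $|R'(x)|\le X|a|$. Thus $|R'(x)|^q\le X^q|a|^q\le|R(x)|^q+(X^q-1)|a|^q$.

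By usefulness, the total gain on $A_a$ is at least $2^{-w-b-1}|A_a|$. Summing (4) and applying (3), we get
$$P(R)-P(R')\ \ge\ 2^{-w-b-1}|A_a|\,|a|^q\ \ge\ \delta P(R).\qquad\Box$$

**Theorem 4.6** *There is an oracle algorithm that, given the truth table of a function $f:\{0,1\}^n\to\{0,1\}$, runs in time $2^{O(n)}$ and outputs either a short expansion of $f$ or an immune set.*

**Proof.** Start with $R=f$ and an empty list. While $R$ is not identically zero, do the following.

1. Compute the least dominant head $a$ and the set $A_a$.
2. Use the oracle to search for a system $\psi$ that is useful for $A_a$. If there is none, output $A_a$ and stop.
3. Append $(a,\psi)$ to the list, and replace $R$ with $R-a\cdot\#\psi$.

If $R$ becomes identically zero, output the list.

A set output in step 2 is nonempty, so it is immune by Lemma 4.4. The list is always an expansion of $f-R$, so an output list is an expansion of $f$.

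Initially $P(R)\le2^n$, and hence Lemma 4.5 applies in every completed round. After $n/\delta$ rounds, the potential would be at most $2^n(1-\delta)^{n/\delta}<1$. An integer-valued function with potential below $1$ is identically zero. The number of rounds is therefore at most $n/\delta=2^{b+o(b)}$.

Each coefficient has $\mathrm{poly}(n)$ bits and each system has $2^b\,\mathrm{poly}(n)$ bits. The list thus has at most $2^{2b+o(b)}\le2^{3b}$ bits. Each round takes time $2^{O(n)}$, by Lemma 4.4 and Proposition 2.4. $\Box$

## 5 Lower bound for expansions

We now construct a Boolean function that has no short expansion. The starting point, as in [18], is that sums of products of an expanded function can be computed quickly.

**Lemma 5.1** *Fix integers $k\ge0$ and $C\ge1$. Suppose that we are given a short expansion of $f:\{0,1\}^n\to\mathbb Z$, and deterministic circuits*
$$\chi:\{0,1\}^{n'}\to\{0,1\},\qquad p_1,\dots,p_k:\{0,1\}^{n'}\to\{0,1\}^n,$$
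*where $n'\le n$ and each circuit has at most $Cn$ gates. Then*
$$\sum_{z\in\{0,1\}^{n'}}\chi(z)\prod_{i=1}^kf(p_i(z))$$
*can be computed deterministically in time $2^{O(\varepsilon n)}$.*

**Proof.** Substitute the expansion for each occurrence of $f$ and multiply out. This gives at most $2^{3bk}$ terms of the form
$$a_{j_1}\cdots a_{j_k}\sum_z\chi(z)\prod_{i=1}^k\#\psi_{j_i}(p_i(z)).$$
The inner sum is the number of satisfying assignments of one system. This system has the variables $z$, each with a trivial unary constraint, and a variable and a constraint for each gate. It requires that $\chi$ output $1$. For each $i$, it also contains a copy of $\psi_{j_i}$ on fresh variables, whose inputs are equated with the outputs of $p_i$.

The system has length $O(s)$ and arities at most $b$, so Proposition 2.4 applies. The number of terms and the cost of the arithmetic are $2^{O(b)}=2^{O(\varepsilon n)}$. $\Box$

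It follows that an expansion of a computation tableau can be checked much faster than the tableau can be read. The next proposition, proved in Appendix B, makes this precise. Set $T=2^{\lfloor n/3\rfloor}$.

**Proposition 5.2** *Fix a nondeterministic one-tape Turing machine $U$. To each nonempty string $u$ with $|u|\le2^{4b}$ one can associate a set of functions $\{0,1\}^n\to\{0,1\}$, called the* records *for $u$, such that the following hold.*

1. *A record for $u$ exists if and only if $U$ accepts $u$ within $T-1$ steps.*
2. *Given $u$ and the truth table of $f$, one can decide deterministically in time $2^{O(n)}$ whether $f$ is a record for $u$.*
3. *Given $u$ and a short expansion of $f:\{0,1\}^n\to\mathbb Z$, one can decide deterministically in time $2^{O(\varepsilon n)}$ whether $f$ is a record for $u$.*

We apply the proposition to a diagonalizing machine in the style of [5, 1].

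**Theorem 5.3** *If $\varepsilon$ is sufficiently small, then there is an oracle algorithm that runs in time $2^{O(n)}$ and outputs the truth table of a function $f:\{0,1\}^n\to\{0,1\}$ having no short expansion.*

**Proof.** Let $N=2^{3b}$, and identify the strings of length $N$ with the numbers $0,\dots,2^N-1$. We call $2^N-1$ the *last* string.

We first define $U$. Its inputs have the form $u_v=\langle e,n,b,s,v\rangle$, where $v\in\{0,1\}^N$ and $e$ is the code of a deterministic machine $M_e$. On input $u_v$, the machine $U$ guesses $v'\in\{0,1\}^N$, and accepts if it verifies both of the following by simulation:

- (i) $M_e$ rejects $(u_0,v)$;
- (ii) $v$ is last, or $M_e$ accepts $(u_{v+1},v')$.

The running time of $U$ is bounded by a fixed polynomial in $|u_v|$ and the number of simulated steps.

Next, define a deterministic machine $M$. On input $(u,v')$, it reads $n,b,s$ from $u$. It accepts if $v'$ is a padded encoding of a short expansion of a record for $u$, and otherwise rejects. Records are taken with respect to $U$, and the test is that of Proposition 5.2(3). From now on, let $e$ be the code of $M$. This is not circular, since $U$ receives $e$ as input. Neither machine depends on $\varepsilon$.

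For large $n$ we have $|u_v|\le2^{4b}$, so $M$ takes time $2^{O(\varepsilon n)}$ on each pair $(u_v,v')$. Hence every computation of $U$ on $u_v$ takes at most $2^{c_2\varepsilon n}$ steps, where $c_2$ is independent of $\varepsilon$. We fix $\varepsilon$ so that $c_2\varepsilon\le1/4$. By Proposition 5.2(1), a record for $u_v$ then exists if and only if $U$ accepts $u_v$.

Call $v$ *certified* if some record for $u_v$ has a short expansion, that is, if $M$ accepts $(u_v,v')$ for some $v'$. One oracle query decides whether $v$ is certified. If $v$ is certified, then $U$ accepts $u_v$.

We claim that $0$ is not certified. Suppose that it is. Whenever $v$ is certified and is not last, $U$ accepts $u_v$, and so $v+1$ is certified by (ii). By induction, $U$ accepts every $u_v$. By (i), $M$ rejects $(u_0,v)$ for every $v$. This says that $0$ is not certified, a contradiction.

By the claim, (i) holds for every $v$. Therefore $U$ accepts $u_v$ if and only if $v$ is last or $v+1$ is certified. If the last string is not certified, let $v^*$ be that string. Otherwise, perform a binary search, maintaining an uncertified lower endpoint and a certified upper endpoint. With at most $N$ queries, this finds an uncertified $v^*$ such that $v^*+1$ is certified.

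In both cases $U$ accepts $u_{v^*}$, so a record $f$ for $u_{v^*}$ exists. By Proposition 5.2(2), we can find one with the oracle in time $2^{O(n)}$. Since $v^*$ is not certified, $f$ has no short expansion. $\Box$

## 6 Lower bound for nondeterministic circuits

Combining the two algorithms gives the main theorem.

**Theorem 6.1** *There are a rational constant $\varepsilon>0$ and a deterministic algorithm with a SAT oracle that have the following property. Let $n$ be sufficiently large, and let $b$ and $s$ be integers with*
$$n^{3/4}\le b\le\varepsilon n,\qquad n\le s\le\varepsilon n\sqrt{\log(n/b)}.$$
*Given $(n,b,s)$, the algorithm runs in time $2^{O(n)}$ and outputs a nonempty set $A\subseteq\{0,1\}^n$ such that each $(s,b)$-system $\varphi$ with $D(\varphi)\subseteq A$ has $|D(\varphi)|<2^{-b}|A|$.*

**Proof.** Compute $f$ by Theorem 5.3, and run the algorithm of Theorem 4.6 on it. As $f$ has no short expansion, the output is an immune set. $\Box$

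A *CNF encoding* of a set $A$ is a CNF formula $F(x,y)$ such that $A=\{x\mid\exists y\,F(x,y)\}$.

**Corollary 6.2** *For each constant $\beta<1$ there are a language $\Lambda\in\mathsf{E}^{\mathsf{NP}}$ and a constant $\eta>0$ such that the following hold for all sufficiently large $n$, where $\Lambda_n=\Lambda\cap\{0,1\}^n$.*

1. *Each nondeterministic circuit accepting $\Lambda_n$ has at least $\eta n\sqrt{\log n}$ gates.*
2. *Each CNF encoding of $\Lambda_n$ has at least $\eta n\sqrt{\log n}$ occurrences of literals.*
3. *Consider nondeterministic circuits with arbitrary gates of fan-in less than $n^\beta$, having at most $\eta n\sqrt{\log n}$ gates and wires in total. Then $\Lambda_n$ is not a union of at most $2^{n^\beta}$ sets accepted by such circuits.*

**Proof.** By increasing $\beta$, we may assume that it is rational and at least $3/4$. Set
$$b=\lceil n^\beta\rceil,\qquad s=\Big\lfloor\varepsilon n\sqrt{\lfloor\log(n/b)\rfloor}\Big\rfloor.$$
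For large $n$ the triple is admissible, and $s$ is at least a positive constant times $n\sqrt{\log n}$. Let $\Lambda_n$ be the set output by the algorithm of Theorem 6.1, and let it be empty for the finitely many remaining $n$. Then $\Lambda\in\mathsf{E}^{\mathsf{NP}}$.

By the theorem, $\Lambda_n$ is not a union of at most $2^b$ sets defined by $(s,b)$-systems. For small enough $\eta$, items 1 and 3 follow by Proposition 2.1. Item 2 follows as well, since a CNF formula with $\ell$ occurrences of literals is computed by a circuit with $O(\ell)$ gates. $\Box$

The complement of $\Lambda$ is also in $\mathsf{E}^{\mathsf{NP}}$, and it gives the same bound for co-nondeterministic circuits.

## 7 Discussion

The factor $\sqrt{\log n}$ in our bound is the saving achieved by Theorem 2.2. The passage from nondeterminism to counting multiplies lengths by a constant and the number of terms by $2^{O(s^{2/3})}$. The latter factor remains $2^{o(n)}$ as long as $s=o(n^{3/2})$, so at present the counting algorithm is what limits the bound.

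We have not given a fast algorithm for $\forall\exists$ sentences. Instead, the proof uses small nondeterministic circuits for many different sets, each chosen in response to the errors made with the earlier ones. These circuits are found with the SAT oracle, as is the function of Theorem 5.3. Our argument therefore does not place the hard language in $\mathsf{E}$, and it says nothing about the nondeterministic circuit size of languages in $\mathsf{P}$ or $\mathsf{NP}$.

Finally, Lemma 4.5 depends on the fact that a witness count vanishes outside the set being defined. We know of no substitute for this fact when circuits have two alternating blocks of quantifiers, or SAT gates of unrestricted fan-in. We leave open whether $\mathsf{E}^{\mathsf{NP}}$ requires superlinear size in these models.

## A Proof of Lemma 3.1

**Proof.** Let $\ell=\lceil\log(4s)\rceil$ and $r=\lceil\sqrt{(s+1)/\ell}\,\rceil$. Then $s+1\le r^2\ell=O(s)$ and $r\ell=O(\sqrt{s\log s})$. Let $\mathbb F$ be the field with $2^\ell\ge2r$ elements. Let $G$ be an $r\times2r$ Vandermonde matrix over $\mathbb F$, so that any $r$ of its columns are linearly independent.

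Choose independent, uniformly random functions $F_1,\dots,F_{2r}:\mathbb F^r\to\mathbb F^r$. Given $y\in\{0,1\}^s$, pad it with zeros and view it as an $r\times r$ matrix over $\mathbb F$. Let $Y=yG$. Obtain $Z$ by applying $F_j$ to column $j$ of $Y$, for each $j$. Define $h(y)$ to be the first $s+1$ bits of $ZG^{\mathsf T}$.

Let $y\ne y'$, and let $Y',Z'$ be the matrices obtained from $y'$. A nonzero row of $y-y'$, multiplied by $G$, has at most $r-1$ zero entries. So there is a set $J$ of $r$ indices such that $Y$ and $Y'$ differ in each column indexed by $J$. The matrix $Z'$ is uniform, and hence so is $Z'G^{\mathsf T}$. Condition on $Z'$ and on the columns of $Z$ outside $J$. The columns of $Z$ in $J$ remain independent and uniform. Since the corresponding columns of $G$ form an invertible matrix, $ZG^{\mathsf T}$ is uniform under this conditioning. This proves the first property.

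For the second, let the auxiliary variables of $\theta_h$ be the bits of $Y$ and $Z$. Use one constraint to determine each row of $Y$ from $y$, and one to determine each column of $Z$ from $Y$. For each row of $Z$, use one more to determine the bits of $z$ that come from that row. The arities are at most $3r\ell$ and sum to at most $10r^2\ell$. Every variable is determined by $y$, so $\#\theta_h(y,z)=[z=h(y)]$. $\Box$

## B Proof of Proposition 5.2

**Proof.** We use a Cook–Levin tableau. We may assume that $U$ has a two-way infinite tape, and that once it accepts it repeats an idle transition. Let $\Sigma$ consist of the tape symbols and the transitions of $U$. A transition specifies the current state and the scanned symbol as well as the action taken. In a tableau, it marks the scanned cell and the step to be performed next. Encode the elements of $\Sigma$ by strings of a fixed length $\kappa$.

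Consider arrays $\tau(i,j)$ of $\kappa$-bit strings, with rows $0\le i<T$ and columns $0\le j<4T$. Column indices are taken modulo $4T$. Since $\varepsilon\le1/16$, we have $|u|\le T$. The array is a *tableau for $u$* if the following hold.

- (a) In row $0$, the first $|u|$ cells describe $u$, with a mark only at cell $0$. This mark has the initial state.
- (b) The other cells of row $0$ are blank.
- (c) Every entry encodes an element of $\Sigma$.
- (d) For $i<T-1$, the entry $\tau(i+1,j)$ has the tape symbol dictated by $\tau(i,j-1)$, $\tau(i,j)$ and $\tau(i,j+1)$. It is a mark exactly when these entries send the head to $j$, and then it has the state that they dictate.
- (e) Each mark in row $T-1$ has the accepting state.

In $T-1$ steps the head stays within distance $T-1$ of cell $0$, so the cyclic indexing has no effect. By induction on the rows, tableaux correspond to accepting computations with $T-1$ steps.

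For large $n$, a triple $(i,j,\ell)$ with $0\le\ell<\kappa$ can be written in $n$ bits, by concatenating binary representations and padding with zeros. Call $f:\{0,1\}^n\to\{0,1\}$ a *record for $u$* if the array whose $(i,j)$ entry has bits $f(i,j,0),\dots,f(i,j,\kappa-1)$ is a tableau for $u$. Items 1 and 2 are immediate.

For item 3, first use Lemma 5.1 to compute
$$\sum_x\big(f(x)^2-f(x)\big)^2=\sum_xf(x)^4-2\sum_xf(x)^3+\sum_xf(x)^2.$$
This is zero if and only if $f$ is Boolean. Reject if it is nonzero. Next, check (a) by computing the $\kappa|u|=2^{O(\varepsilon n)}$ relevant values of $f$. Each value $f(x)$ is given by Lemma 5.1, with $\chi(z)=[z=x]$ and $p_1(z)=z$.

At a position $(i,j)$, conditions (b)–(e) involve at most four entries. They thus depend on $4\kappa$ values $f(p_1(i,j)),\dots,f(p_{4\kappa}(i,j))$; in the last row, take $i+1$ modulo $T$ and ignore that entry. The addresses $p_\ell$ need only increments and decrements, so they have circuits with $O(n)$ gates.

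For $\alpha\in\{0,1\}^{4\kappa}$, let $\chi_\alpha(i,j)$ be $1$ if the values $\alpha$ would violate one of (b)–(e) at $(i,j)$, and $0$ otherwise. This function needs only the tests $i=0$, $i=T-1$ and $j\ge|u|$, so it also has a circuit with $O(n)$ gates. All of these circuits can be constructed in time $\mathrm{poly}(n)$ from $n$ and $|u|$. Writing $f_1=f$ and $f_0=1-f$, the number of positions with a violation is
$$\sum_{\alpha}\ \sum_{i,j}\ \chi_\alpha(i,j)\prod_{\ell=1}^{4\kappa}f_{\alpha_\ell}(p_\ell(i,j)).$$
Multiplying out gives a constant number of sums of the form in Lemma 5.1. Accept if and only if the total is zero. The running time is $2^{O(\varepsilon n)}$. $\Box$
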